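\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\bar\eta}
\newcommand{\hn}{\hat\nu}
\newcommand{\bn}{\bar\nu}
\newcommand{\X}{\mathbb X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ent}{\operatorname{Ent}}
\title{An Eyring--Kramers law for the stirring process\\ with weak boundary dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the stirring process on $N$ sites in weak contact with two reservoirs, whose rates are arbitrary functions of a window of $K$ sites. Suppose that the hydrodynamic equation is bistable and that the coupling constant is small but independent of $N$. We prove that the transition time between the two stable profiles is asymptotically exponential, with mean $(C_*+o(1))N^{\gamma}e^{NV_*}$. Here $V_*$ is the action of a heteroclinic orbit of macroscopic fluctuation theory. The exponent $\gamma$ is an explicit integral along this orbit, and it does not vanish in general. As a consequence we determine, up to a factor $1+o(1)$, the weights of the two phases in the non-equilibrium stationary state.
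\end{abstract}

\section{Introduction}

A hydrodynamic limit describes a particle system on bounded time intervals, and a central limit theorem gives the first correction to it. When the limiting equation has several stable solutions, neither result says how long the system stays near one of them, or which one the stationary state selects. Both questions are decided by rare transitions. For reversible diffusions their mean time is given by the Eyring--Kramers law. We prove such a law for a lattice gas driven out of equilibrium through its boundary.

\medskip
\textbf{The model under investigation.} Particles are stirred at a rate of order $N^2$, and are created and removed near the two ends at rates of order $N$. The current reservoirs of \cite{DPTV}, studied further in \cite{EGN}, are of this kind. Birmpa, Gon\c calves and Tsagkarogiannis \cite{BGT} proved Gaussian fluctuations for them, starting from product measures. They list as open directions the stationary state, the use of the entropy method of \cite{JM}, and the general boundary mechanisms of Landim, Mangi and Salvador \cite{LMS}. For the latter, \cite{LMS} proves the hydrodynamic limit and dynamical large deviations, and shows that there can be several stationary profiles. This is the situation considered here.

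\medskip
\textbf{Transitions between stable profiles.} The Eyring--Kramers law was proved for reversible diffusions in \cite{BEGK}, and for non-reversible diffusions with a Gibbs invariant measure in \cite{LMaS,LS}. For an unknown invariant measure, see the formula derived in \cite{BR} and the finite-dimensional exit problem solved in \cite{LMN}. For stirring with births and deaths in the bulk, metastability is posed as an open problem in \cite{FLT}, and exponential lower bounds appear in \cite{Ts}. We know of no earlier sharp transition time for a boundary-driven lattice gas. Our model has no detailed balance, its invariant measure and quasi-potential are unknown, and its transition path is not homogeneous in space.

The prefactor contains a power of $N$ that large deviations cannot detect. Its source is the term $N\be_1\be_2$ in the expansion of a nonlinear boundary rate in centered occupation variables. Two stirring particles near an end of the segment form a planar random walk, so the time integral of this term has variance of order $\log N$. A similar logarithm is removed by Wick renormalization in the two-dimensional Allen--Cahn equation \cite{BDW}. Here it arises in one dimension and remains in the answer.

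\medskip
\textbf{The choice of the test function.} We apply Dynkin's formula to an approximate solution of the Poisson equation, an approach to metastability surveyed in \cite{Seo}. Our test function is a function of one reaction coordinate, multiplied by the exponential of a polynomial corrector. The error is integrated against the occupation measure of the process, for which we prove an $L^q$ bound with $q$ close to one. This bound replaces the correlation estimates of \cite{BGT}. It uses flows as in \cite{JM}, combined with a logarithmic Sobolev inequality at small coupling as in \cite{GJMM,CLT}.

\medskip
\textbf{Future problems.} We do not treat large coupling, where the transition path might cease to be unique. We prove that the constant $C_*$ exists, but we do not give a closed formula for it. It would also be natural to study degenerate saddles.

\section{Statement of results}

\subsection{The model}

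Let $\eta\in\{0,1\}^{\{1,\dots,N\}}$, $u_x=(x-\frac12)/N$ and $s_x=1-2\eta_x$. Fix $K\ge2$ and the windows $I_0=\{1,\dots,K\}$ and $I_1=\{N-K+1,\dots,N\}$. For a bond $e=\{x,x+1\}$, let $\eta^e$ be $\eta$ with the values at $x$ and $x+1$ exchanged. Let $\eta^y$ be $\eta$ flipped at $y$. Write $\nabla_eG=G(\eta^e)-G(\eta)$ and $\nabla_yG=G(\eta^y)-G(\eta)$. The generator is
\begin{equation}
LG=\kappa^{-1}N^2\sum_e\nabla_eG+N\sum_{\sigma=0,1}\sum_{y\in I_\sigma}c_y(\eta)\nabla_yG .
\end{equation}
For $y\in I_\sigma$, the rate $c_y\ge0$ is a fixed function of the configuration in $I_\sigma$. Up to a time change, $\kappa>0$ is the intensity $j$ of \cite{BGT}. We denote the jump rates of $L$ by $R(\eta,\eta')$.

Let $B_\sigma(\varrho)$ and $D_\sigma(\varrho)$ be the means of $\sum_{y\in I_\sigma}(1-\eta_y)c_y$ and $\sum_{y\in I_\sigma}\eta_yc_y$ under the Bernoulli measure of density $\varrho$. Put $B=B_0+B_1$ and $D=D_0+D_1$.

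\medskip
\noindent\textbf{Assumption 1.} $B(0)>0$, $D(1)>0$, and $B-D$ has exactly three zeros $a_0<b_0<a_0'$ in $[0,1]$, all simple.

\subsection{Hydrodynamic limit and transition path}

The hydrodynamic equation \cite{LMS} is $\partial_t\rho=\kappa^{-1}\rho''$, with boundary conditions $-\rho'(0)=\kappa(B_0-D_0)(\rho(0))$ and $\rho'(1)=\kappa(B_1-D_1)(\rho(1))$. With $\chi(\varrho)=\varrho(1-\varrho)$, the large deviation Hamiltonian is
\begin{gather*}
\cH(\rho,p)=\frac1\kappa\int_0^1\big(-\rho'p'+\chi(\rho)p'^2\big)du+\sum_\sigma h^\sigma(\rho(\sigma),p(\sigma)),\\
h^\sigma(\varrho,p)=B_\sigma(\varrho)(e^p-1)+D_\sigma(\varrho)(e^{-p}-1).
\end{gather*}
Neither limit theorem is used below. Fix a small $\delta>0$ and let $\mathcal I=[a_0-2\delta,b_0+2\delta]$.

\begin{proposition}\label{p:path}
For small $\kappa$ there are functions $\rho_r(u)$, $\ell_r(u)$, $P(r)$, $w(r)$ of $r\in\mathcal I$ and $u\in[0,1]$ such that, with $p_r=P(r)\ell_r$,
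\begin{equation}\label{ham}
\int\rho_r=r,\quad\int\ell_r\partial_r\rho_r=1,\quad\cH(\rho_r,p_r)=0,\quad w\partial_r\rho_r=\partial_p\cH,\quad w\partial_rp_r=-\partial_\rho\cH .
\end{equation}
The functions $\rho_r-r$, $\ell_r-1$, $P-\log(D/B)$ and $w-(D-B)$ are $O(\kappa)$ in $C^6$. Moreover, $P$ and $w$ have the same two simple zeros $a<b$.
\end{proposition}

The proof is in Appendix \ref{a:path}. The profiles $\rho_a$ and $\rho_b$ are stationary solutions of the hydrodynamic equation, and the flow $\dot r=w(r)$ gives a zero-energy orbit from the first to the second. Set
\[
V(r)=\int_a^rP,\qquad V_*=V(b),\qquad\Sigma=w/P>0 .
\]
Thus $V_*$ is the action of the orbit. Finally, let
\begin{equation}\label{gamma}
\gamma=-\frac\kappa\pi\sum_{\sigma=0,1}\int_a^b h^\sigma_{\varrho\varrho}\Big(\chi^2h^\sigma_{\varrho\varrho}+2\chi h^\sigma_{\varrho p}+h^\sigma_{pp}-\chi'h^\sigma_p\Big)\frac{dr}{w(r)} .
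\end{equation}
Subscripts denote derivatives, and everything is evaluated at $(\rho_r(\sigma),p_r(\sigma))$. The integrand is bounded, because $h^\sigma_{\varrho\varrho}=O(P)$.

\subsection{Transition times}

Let $r(\eta)=N^{-1}\sum_x\eta_x$, and let $\tau$ be the hitting time of $\Omega_+=\{r\ge b_0+\delta\}$. Put $\Omega_-=\{r\le b_0-\delta\}$.

\begin{theorem}[Eyring--Kramers law]\label{t:main}
Let Assumption 1 hold and let $\delta$ be small. There is $\kappa_0>0$ such that for every $\kappa\in(0,\kappa_0)$ there is $C_*\in(0,\infty)$ with the following property. As $N\to\infty$, uniformly over initial configurations $\eta^0\in\Omega_-$,
\[
\mathbb E_{\eta^0}[\tau]=(C_*+o(1))\,N^\gamma e^{NV_*},
\]
and $\tau/\mathbb E_{\eta^0}[\tau]$ converges in law to an exponential variable of mean one.
\end{theorem}

Exchanging particles and holes gives constants $C_*',\gamma',V_*'$ for the opposite transition.

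\begin{corollary}[Stationary state]\label{c:ness}
For small $\kappa$, the stationary measure $\mu_N$ satisfies $\mu_N(\Omega_-\cup\Omega_+)\to1$ and
\[
\frac{\mu_N(\Omega_-)}{\mu_N(\Omega_+)}=(1+o(1))\frac{C_*}{C_*'}\,N^{\gamma-\gamma'}e^{N(V_*-V_*')} .
\]
\end{corollary}

\begin{remark}
The exponent $\gamma$ need not vanish. Let only site $1$ flip, at rate $(1-ts_1s_2)(1-ts_1s_3)$. With $m=2r-1$ we have $B=(1-r)(1+tm)^2$, $D=r(1-tm)^2$ and $B-D=(2t-1)m-t^2m^3$. So Assumption 1 holds for $\frac12<t<1$. At $\kappa=0$ we have $h^0_{\varrho\varrho}/w=B''/B-D''/D$. As $t\downarrow\frac12$, this is $(12+o(1))|m|$ on $(a_0,b_0)$, and the bracket in \eqref{gamma} tends to $1$. Hence $\gamma<0$ for $t$ near $\frac12$ and small $\kappa$. This persists if one adds the current reservoirs of \cite{BGT} with a small intensity, and then the stable profiles carry a current.
\end{remark}

\subsection{Estimates on the occupation measure}\label{s:est}

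We now state the two estimates from which the theorem follows. They involve parameters chosen in this order: $\beta>0$ small, then $q>1$ with large conjugate exponent $q'$, then $\kappa$ small. The letter $\varepsilon$ denotes any quantity $C(1/q'+\kappa)$, so that $\varepsilon\ll\beta$. The constants in $\varepsilon$, in $N^{C\beta}$ and in $O(\kappa)$ do not depend on these parameters, and $N$ is always large.

Extend $\rho_r$ and $\ell_r$ to all $r\in[0,b_0+2\delta]$, keeping $\int\rho_r=r$ and the $O(\kappa)$ bounds, with $\rho_r\equiv r$ and $\ell_r\equiv1$ for $r\le r_0:=a_0-3\delta$. Extend $P$ as a constant to the left of $\mathcal I$. We take $\delta$ so small that:
\begin{itemize}
\item $P$ is monotone on each side of $[a,b]$;
\item $V>0$ on $(a,b_0+2\delta]$, and $V(0)<V_*/2$;
\item $D/B$ attains its maximum over $[0,a_0-2\delta]$ at the right endpoint.
\end{itemize}
With $r=r(\eta)$, define the centered variables and the \emph{reaction coordinate} by
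\[
\be_x=\eta_x-\rho_r(u_x),\qquad z=r+Z_1,\qquad Z_1=\frac1N\sum_x(\ell_r(u_x)-1)\be_x .
\]
Note that $|z-r|\le C\kappa$. Let $\nu_r$ be the product measure with marginals $\rho_r(u_x)$. Let $\hn$ be the probability measure proportional to $\nu_{r(\eta)\vee r_0}(\eta)$ on configurations with at most $\lceil N(b_0+\delta)\rceil$ particles. We write $\|\cdot\|_p$ for the norm of $L^p(\hn)$, and $\Gamma(G)=N^2\sum_e(\nabla_eG)^2$.

Let $J=[a-N^{\beta-1/2},b+N^{\beta-1/2}]$, and let $J'$ be its $N^{-1/2}$-neighborhood. With $\bar z$ the point of $J$ nearest to $z$, put
\begin{gather*}
\vartheta(z)=\tfrac12(P(\bar z)-P(z))\ge0,\qquad d(z)=\big((z-a)^2(z-b)^2+N^{-1}\big)^{1/2},\\
\omega=\frac1{d(z)}\exp\Big(N\int_a^z(P+\vartheta)\Big).
\end{gather*}
Thus $\omega\asymp e^{NV(z)}/d(z)$ on $J'$. For $\lambda\ge0$ and $\eta^0\in\Omega_-$, define
\[
\alpha(G)=\mathbb E_{\eta^0}\int_0^\tau e^{-\lambda t}G(\eta(t))\,dt,\qquad f=\omega\frac{d\alpha}{d\hn},\qquad\X=\|f\|_q+\hn[\Gamma(f^{q/2})]^{1/2}\|f\|_q^{1-q/2}.
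\]

\begin{proposition}[Regularity]\label{p:reg}
For some $c>0$, uniformly in $\lambda$ and $\eta^0$,
\[
\X\le N^\varepsilon\alpha(\omega\mathbf 1_{z\in J'})+e^{N(V_*-c)} .
\]
\end{proposition}

Call $\psi\in C^2$ \emph{admissible} if $\psi=0$ to the left of $\min J-2N^{-1/2}$, $\psi(a)\ge c>0$, $0\le\psi'\le C/d$ and $|\psi''|\le C\sqrt N/d$. In particular $\psi\le C\log N$.

\begin{proposition}[Test functions]\label{p:test}
There are functions $\Lambda(z)$ and $F(\eta)$, depending on $N$, with the following properties.
\begin{enumerate}
\item[(i)] $\Lambda(a)=0$, $\Lambda'$ is supported in $[a+N^{-\beta},b-N^{-\beta}]$, and $|\Lambda|\le\varepsilon\log N$. Moreover, $\Lambda(b)-\gamma\log N$ has a finite limit.
\item[(ii)] $F=0$ unless $r\in[a+N^{-\beta},b-N^{-\beta}]$. Also $|F|\le C\kappa N$ and $\|e^{\pm F}\|_{4q'}\le N^\varepsilon$.
\item[(iii)] For admissible $\psi$, put $E=e^{NV+\Lambda}$, $\varphi(z)=\int_{-\infty}^zE\psi$ and $\Phi=\varphi(z)\exp(F\mathbf 1_{z\le b})$. Then
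\[
\big|N\alpha(L\Phi)-\alpha\big(e^F(E\Sigma\psi')(z)\big)\big|\le N^{-\beta/6}\X .
\]
\end{enumerate}
\end{proposition}

\section{Proof of Theorem \ref{t:main}}

\subsection{Auxiliary martingales}

Put
\[
T_N=\frac{2\pi\,e^{NV_*+\Lambda(b)}}{\Sigma(a)\sqrt{P'(a)|P'(b)|}},\qquad\lambda=\frac t{T_N},
\]
with $t\ge0$ fixed. By Proposition \ref{p:test}(i), $T_N=(C_*+o(1))N^\gamma e^{NV_*}$. Stopping the discounted Dynkin martingale of $\Phi$ at $\tau$ gives
\begin{equation}\label{dynkin}
\mathbb E[e^{-\lambda\tau}\Phi(\eta(\tau))]-\Phi(\eta^0)+\lambda\alpha(\Phi)=\alpha(L\Phi).
\end{equation}
We repeatedly use $|\alpha(\omega G)|\le\X\|G\|_{q'}$.

Since $|z-r|\le C\kappa$ and $|F|\le C\kappa N$, we have $N\Phi(\eta^0)\le e^{-cN}T_N$. On $\{z\le b\}$ we have $\Phi\le e^{CN^{2\beta}}\omega e^F$. On $\{z>b\}$ we have $\Phi\le N^CT_N$ and $\omega\ge e^{cN}$. Hence $N\lambda\alpha(\Phi)\le e^{-cN}\X$, and
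\begin{equation}\label{master}
N\,\mathbb E\big[e^{-\lambda\tau}\varphi(z(\eta(\tau)))\big]=\alpha(e^FE\Sigma\psi')+O\big(N^{-\beta/6}\X+e^{-cN}T_N\big).
\end{equation}
At time $\tau$ we have $z\ge b+\delta/2$. So $\varphi$ on the left can be evaluated by Laplace's method at $b$.

\subsection{Estimation of $\X$}

Choose an admissible $\psi$ with $\psi'=1/d$ on $J'$, and put $\mathbb Y=\alpha(\omega e^{\Lambda+F}\mathbf 1_{z\in J'})$. Then \eqref{master} gives
\[
\mathbb Y\le C\sqrt N\log N\,T_N+CN^{-\beta/6}\X .
\]
By Cauchy--Schwarz and Proposition \ref{p:test}(i)--(ii), $\alpha(\omega\mathbf 1_{z\in J'})^2\le N^\varepsilon\X\mathbb Y$. Proposition \ref{p:reg} then yields $\X\le N^\varepsilon\mathbb Y+e^{-cN}T_N$. Since $\varepsilon\ll\beta$, we conclude that
\begin{equation}\label{Xbound}
\X\le N^{\varepsilon}\sqrt N\,T_N .
\end{equation}

\subsection{The law of the transition time}

Let $\varkappa(z)$ be a smooth cutoff, equal to $1$ for $|z-a|\le N^{\beta-1/2}/2$ and to $0$ for $|z-a|\ge N^{\beta-1/2}$. Choose $\psi'=\sqrt Ne^{-NV}\varkappa/\Sigma$, which is admissible. By Laplace's method at $a$ and at $b$, the left side of \eqref{master} is $(1+o(1))\sqrt N\,T_N\mathbb E[e^{-\lambda\tau}]$.

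The first term on the right is $\sqrt N\alpha(\varkappa e^F)$. Where $\varkappa\ne1$, we have $\omega\ge e^{cN^{2\beta}}$. Where $\varkappa F\ne0$, we have $|z-r|\ge N^{-\beta}/2$. By Hoeffding's inequality, the $\hn$-probability of this event is smaller than any power of $N$. So \eqref{Xbound} gives $\alpha(\varkappa e^F)=\alpha(1)+o(T_N)$, and
\[
T_N\,\mathbb E[e^{-\lambda\tau}]=\alpha(1)+o(T_N).
\]
For $t=0$ this says $\mathbb E[\tau]=(1+o(1))T_N$. For $t>0$ we have $\lambda\alpha(1)=1-\mathbb E[e^{-\lambda\tau}]$, so $\mathbb E[e^{-t\tau/T_N}]\to1/(1+t)$. All bounds are uniform in $\eta^0$. \qed

\begin{proof}[Proof of Corollary \ref{c:ness}]
The stationary measure is unique, since every configuration leads to every configuration of density near $\frac12$. Cut a trajectory at its alternating hitting times of $\Omega_-$ and $\Omega_+$. The two kinds of pieces have mean lengths $(1+o(1))T_N$ and $(1+o(1))T_N'$, uniformly in their starting points, where $T_N'$ refers to the opposite transition. A piece of the first kind spends no time in $\Omega_+$. By \eqref{Xbound} it spends a mean time $o(T_N)$ outside $\Omega_-$, since $\omega\ge e^{cN}$ there. The symmetric statement holds for the second kind. The ergodic theorem concludes the proof.
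\end{proof}

\section{Estimates at a fixed number of particles}

A \emph{slice} is a level set of $r$, and $\bn$ denotes $\hn$ conditioned on a slice. In this section $r\ge r_0$, unless stated otherwise. On a slice $\sum_x\be_x=O(1/N)$, and the local limit theorem gives $\bn\le C\sqrt N\nu_r$.

Write $\be_A=\prod_{x\in A}\be_x$. For a smooth profile $k_r(u)$, we call $Z=N^{-1}\sum k_r(u_x)\be_x$ a \emph{statistic}, and $\Pi=\sum k_r(u_x)\be_x\be_{x+1}$ a \emph{pair sum}. In sums over bonds, $e=\{x,x+1\}$.

Let $\mu=\log(\rho_r/(1-\rho_r))$, and define $\iota_e$ by
\[
\be_x-\be_{x+1}+N^{-1}\iota_e=\eta_x(1-\eta_{x+1})-e^{\mu(u_x)-\mu(u_{x+1})}\eta_{x+1}(1-\eta_x).
\]
Then $\iota_e$ is bounded and $\nu_r$-centered. If $H$ does not depend on the sites of $e$, the change of variables $\eta\mapsto\eta^e$ gives
\begin{equation}\label{ibp}
\bn\big[GH(\be_x-\be_{x+1}+N^{-1}\iota_e)\big]=-\bn\big[H\eta_x(1-\eta_{x+1})\nabla_eG\big].
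\end{equation}

\subsection{Quadratic form bounds}

In this subsection the constants do not depend on $\kappa$. The first lemma is proved in Appendix \ref{a:lsi}.

\begin{lemma}\label{l:lsi}
If $\bn[G^2]=1$, then $\bn[G^2\log G^2]\le C\bn[\Gamma(G)]+C\log N$.
\end{lemma}

Write $Q\preceq Q'$ if $\bn[G^2(Q-Q')]\le C\bn[\Gamma(G)]+C\log N\,\bn[G^2]$ for all $G$.

\begin{lemma}\label{l:form}
Let $A$ be a nonempty subset of one window.
\begin{enumerate}
\item[(a)] The functions $NZ^2$, $\Pi^2/N$, $\pm\Pi$ and $\pm N(\be_x-\be_{x+1})$ are $\preceq0$. So is $\pm N\be_A$ if $|A|\ge2$.
\item[(b)] If $T$ is bounded and $|\nabla_eT|\le CN^{-2}$, then $NT\be_A\preceq tNT^2$ for every fixed $t>0$. This also holds when $r<r_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the entropy inequality and Lemma \ref{l:lsi}, $Q\preceq0$ whenever $\nu_r[e^{cQ}]\le N^C$.

Let $v$ be a vector of bounded centered variables, with $v_x$ depending only on $\eta_x,\eta_{x+1}$. By Hoeffding's inequality, $\nu_r[e^{k\cdot v}]\le e^{C|k|^2}$ for all vectors $k$. Let $\mathsf M$ be a matrix with $\|\mathsf M\|\le C$ and $\|\mathsf M\|_{HS}^2\le C\log N$. Writing $e^{c|\mathsf Mv|^2}$ as a Gaussian integral gives
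\begin{equation}\label{gauss}
\nu_r[e^{c|\mathsf Mv|^2}]\le\det(1-Cc\,\mathsf M\mathsf M^T)^{-1/2}\le N^C
\end{equation}
for small $c$. This handles $NZ^2$ and $\Pi^2/N$, for all bounded profiles.

Next consider $Q=N\sum_e(\mathsf M\be)_e(\be_x-\be_{x+1})$, where $|\mathsf M(e,y)|\le C/(x+y)$ and $\mathsf M(e,y)=0$ unless $y$ lies on one prescribed side of $e$. By Hilbert's inequality, \eqref{gauss} applies to $\mathsf M$. Formula \eqref{ibp} with $G^2$ in place of $G$, and Cauchy--Schwarz, give
\[
Q\preceq C|\mathsf M\be|^2+\Big|\sum_e\iota_e(\mathsf M\be)_e\Big| .
\]
Restricted to bonds of one parity, the last sum is a martingale. So its exponential moments of order $c$ are at most $C\nu_r[e^{Cc^2|\mathsf M\be|^2}]$. Hence $Q\preceq0$. The same holds after multiplying $Q$ by a bounded function of the sites that it does not involve.

In $\Pi$, replace $\be_{x+1}$ by the average of $\be$ over the last third of the segment when $x\le N/2$. When $x>N/2$, replace $\be_x$ by the average over the first third. The two errors have the form $Q$, and what remains is bounded by terms $NZ^2$.

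For $N\be_A$ with $A\subset I_0$, let $m_k$ be the average of $\be$ over $(2^k,2^{k+1}]$. Replace the two rightmost factors of $\be_A$ by $m_km_{k+1}$, for a fixed $k$ with $2^k\ge K$. Then pass from $m_km_{k+1}$ to $m_km_{k+2}$ to $m_{k+1}m_{k+2}$, and repeat until $2^k\asymp N$. Each difference $m_i-m_{i+1}$ is a sum of gradients with bounded coefficients within its two blocks. So the errors add up to two terms of the form $Q$, and the final term is again bounded by terms $NZ^2$. The claim for a single gradient follows directly from \eqref{ibp}.

For (b), replace the factor at $y=\max A$ by the average of $\be$ over $[y,N]$, which is $O(1/N)$. The error is $\sum_ek_e(\be_x-\be_{x+1})$ with $|k_e|\le1$. Apply \eqref{ibp} to $G^2T$, and use
\[
N|T\,G\,\nabla_eG|\le tG^2T^2+t^{-1}N^2(\nabla_eG)^2 .
\]
The remaining term $|T\sum k_e\iota_e|$ is at most $tNT^2+(\sum k_e\iota_e)^2/(tN)$, and \eqref{gauss} applies. For $r<r_0$ we have $\iota_e=0$, so Lemma \ref{l:lsi} is not needed.
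\end{proof}

\subsection{Negligible terms}

Polynomials are combinations of the $\be_A$ of bounded degree, with coefficients depending on $r$. We write $\|\cdot\|$ for their norm in $L^2(\nu_r)$, which is equivalent to the $\ell^2$ norm of the coefficients. Define the dual stirring operator by $\cS\be_A=\sum_e(\be_{A^e}-\be_A)$, where $A^e$ is the image of $A$ under the exchange. Using the $\ell^2$ product, put $\|U\|_{\pm}^2=\langle U,(1-N^2\cS)^{\pm1}U\rangle$.

We write $Q=O_*(t)$ if, for every $p>q'$ and every function $M$ supported on the slices under consideration,
\[
|\hn[fMQ]|\le t(\log N)^{C}\,\X\,\big\||M|+\Gamma(M)^{1/2}\big\|_p .
\]
By H\"older's inequality, a function whose $L^p$ norms are all at most $t(\log N)^C$ is $O_*(t)$. If $|M'|+\Gamma(M')^{1/2}$ is such a function, then $M'O_*(t')=O_*(tt')$. For example, $Z\,O_*(t')=O_*(t'N^{-1/2})$.

Hypercontractivity \cite[Chapter 10]{OD} says that $\|Q\|_{L^p(\nu_r)}\le(Cp)^{k/2}\|Q\|$ for polynomials of degree $k$. Taking $p=\log N$ shows that every fixed $L^p(\bn)$ norm of $Q$ is at most $(\log N)^C\|Q\|$.

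\begin{lemma}\label{l:dual}
\begin{enumerate}
\item[(a)] If the polynomial $H_e$ does not involve $e$, then $\sum_eH_e(\be_x-\be_{x+1})=O_*(t)$ with $t^2=N^{-2}\sum\|H_e\|^2$. Every polynomial $Q$ is $O_*(\|Q\|_-)$.
\item[(b)] Let $\|Q\|\le1$. If every monomial of $Q$ meets a given set of $k$ sites, then $Q=O_*(\sqrt{k/N})$. If every monomial contains two neighboring sites, then $Q=O_*(N^{-1/2})$. If every monomial contains two given sites, then $Q=O_*(N^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each monomial of $\sum H_e\iota_e$ arises from boundedly many bonds, so
\begin{equation}\label{create}
\Big\|\sum_eH_e\iota_e\Big\|^2\le C\sum_e\|H_e\|^2 .
\end{equation}
Now use \eqref{ibp} with $G=fM$, together with
\[
|\nabla_ef|\le2|\nabla_ef^{q/2}|\big(f^{1-q/2}+f(\eta^e)^{1-q/2}\big).
\]
Cauchy--Schwarz and H\"older bound the result by
\[
C\X\,\Big\|\big(|M|+\Gamma(M)^{1/2}\big)\Big(N^{-2}\sum H_e^2\Big)^{1/2}\Big\|_{q'} ,
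\]
which proves the first claim. For the second, write $Q=U-N^2\cS U$, so that $\|U\|_+=\|Q\|_-$. Then $N^2\cS U$ has the form just treated, with $t\le C\|U\|_+$.

(b) Map $\{x_1<\dots<x_n\}$ to $(x_i-i)_{i\le n}$, and extend the coefficients of a polynomial $U$ symmetrically to the cube. This changes $\|U\|_+$ by a bounded factor. The discrete Sobolev inequality in one variable bounds the sum of squares over a coordinate hyperplane or a diagonal by $CN^{-1}\|U\|_+^2$. In two variables it bounds the sum with two coordinates fixed by $CN^{-2}\log N\|U\|_+^2$. The claims follow by duality and (a).
\end{proof}

To compare quadratic polynomials with kernels on $[0,1]^2$, let $U$ have degree two. Let $\tilde U$ be the bilinear interpolation of $(u_x,u_y)\mapsto NU(\{x,y\})$, completed by neighboring values on the diagonal and near the edges. Then $\|\tilde U\|_{H^1}\le C\|U\|_+$. Write $H^{-s}$ for the dual of $H^s$. For symmetric $W\in H^{-1}$, define the polynomial $\cQ(W)$ by $\langle\cQ(W),U\rangle=\frac12W(\tilde U)$. By Lemma \ref{l:dual},
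\begin{equation}\label{Qbound}
\cQ(W)=O_*(\|W\|_{H^{-1}}).
\end{equation}

Let $\mathbb B$ be the sum of $L^{3/2}([0,1]^2)$ and of the $L^2$ spaces of the four edges and of the diagonal. Then $\mathbb B\subset H^{-3/5}$. Shifts of size $O(1/N)$ change $\tilde U$ in $L^3$, and its traces in $L^2$, by $O(N^{-1/2}\|U\|_+)$. Consequently, if a lattice kernel $W_N$, read as a step function on the square and on these lines, is within $t$ of $W$ in $\mathbb B$, then
\begin{equation}\label{riemann}
\frac1N\sum_{x<y}W_N(x,y)\be_x\be_y=\cQ(W)+O_*\big(t+N^{-1/2}\|W\|_{\mathbb B}\big).
\end{equation}

\section{Regularity of the occupation measure}

Let $\xi=N(z(\eta')-z(\eta))$ be the rescaled jump of the reaction coordinate. Define
\begin{gather*}
\mathcal K_\theta=\sum_{\eta'}R(\eta,\eta')(e^{\theta\xi}-1),\qquad
\mathcal K^*_\theta=\sum_{\eta'}\Big(R(\eta',\eta)\frac{\hn(\eta')}{\hn(\eta)}e^{-\theta\xi}-R(\eta,\eta')\Big),\\
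\cM=\sum_{\eta'}R(\eta,\eta')\int_0^\xi e^{P(z)t}\Big(1+\frac{P'(z)t^2}{2N}\Big)dt,\qquad
\cN=\frac1N\sum_{\eta'}R(\eta,\eta')\int_0^\xi te^{P(z)t}dt .
\end{gather*}
Call a function $\phi_\sigma$ of the window $I_\sigma$ \emph{flat} if its Bernoulli mean vanishes, together with its first derivative, at the density $\rho_r(\sigma)$. Up to $O(1/N)$, a flat function is a combination of gradients $\be_y-\be_{y+1}$ and of monomials of degree at least two. We write $|Z|$ for a finite sum of absolute values of statistics and of normalized pair sums $\Pi/N$. The next lemma is proved in Appendix \ref{a:gen}.

\begin{lemma}\label{l:gen}
Let $r\ge a_0-\delta$.
\begin{enumerate}
\item[(a)] Let $\theta=P(z)+T$, with $T$ a bounded Lipschitz function of $z$. Uniformly in $\kappa$, each of $\mathcal K_\theta$ and $\mathcal K_\theta^*$ has the form
\[
N\cH\big(\rho_r,(P(r)+T)\ell_r\big)+N(\phi_0+\phi_1)+\Pi+N\sum_AT_A\be_A+O\big(1+N|Z|^2+N|T||Z|\big).
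\]
Here $\phi_\sigma$ is flat, $A$ ranges over the nonempty subsets of each window, $|T_A|\le C(|T|+|Z|)$ and $|\nabla_eT_A|\le CN^{-2}$.
\item[(b)] We have $\cN=\Sigma(r)+O_*(N^{-1/2})$ and
\[
\cM=N(\phi_0+\phi_1)+\cQ(W)+c(r)+O_*(N^{-1/2})=O_*(1).
\]
Here $\phi_\sigma$ is a combination of gradients and of monomials of degree at least two in $I_\sigma$, and $W\in\mathbb B$. The coefficients of $\phi_\sigma$, as well as $W$ and $c$, are $C^3$ in $r$ and independent of $N$. The degree-two coefficients of $P\phi_\sigma$ add up to $\frac12h^\sigma_{\varrho\varrho}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:reg}]
Put $G=f^{q/2}$ and $\theta=N^{-1}\partial_z\log\omega$. Then $\theta$ is Lipschitz, and $T=\theta-P=\vartheta+O(1/(Nd))$. Apply \eqref{dynkin} to $\omega f^{q-1}$, which vanishes on $\Omega_+$. The weighted arithmetic--geometric mean inequality gives
\[
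f(\eta)f(\eta')^{q-1}\le\tfrac1qG(\eta)^2+\tfrac1{q'}G(\eta')^2-\tfrac1{q'}\big(G(\eta)-G(\eta')\big)^2 .
\]
Since $\omega(\eta')/\omega(\eta)=\exp(\theta\xi+O(\xi^2/N))$, we obtain
\begin{equation}\label{energy}
\frac c{q'\kappa}\hn[\Gamma(G)]\le\hn\Big[G^2\Big(\frac{\mathcal K_\theta}q+\frac{\mathcal K^*_\theta}{q'}+C\Big)\Big]+\omega(\eta^0)f(\eta^0)^{q-1}.
\end{equation}
Every atom of $\hn$ is at least $e^{-CN}$. So for large $q'$, the last term is at most $\|f\|_q^{q-1}S_N$, where $S_N=e^{N(V_*-c)}$.

Let $\mathcal C=N|P(z)|\vartheta(z)$. We claim that $\mathcal K_\theta/q+\mathcal K^*_\theta/q'\preceq-c\,\mathcal C$ on every slice.

Suppose first that $r\ge a_0-\delta$. The function $\theta\mapsto\cH(\rho_r,\theta\ell_r)$ is uniformly convex and vanishes at $0$ and at $P(r)$. So the first term in Lemma \ref{l:gen}(a) equals $N(P(r)+T)T$ times a factor between two positive constants. Where $\vartheta>0$, we have $P<0$ and $\vartheta\le|P|/2$. Also $|P|\le Cd$ everywhere. Hence this term is at most $-c\,\mathcal C+C+CN|T||Z|$, and $NT^2\le C\mathcal C+C$. The claim follows from Lemma \ref{l:form}.

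Suppose next that $r<a_0-\delta$. Then $\mathcal C\asymp N$ and $\theta=P(r)/2+O(\kappa)+o(1)$. Formulas \eqref{flip} and \eqref{bulk} give $\mathcal K^*_\theta\le CN$ and
\[
\mathcal K_\theta=N(h^0+h^1)\big(r,P(r)/2\big)+N\sum_AT_A(r)\be_A+O(N|Z|+\kappa N)+o(N),
\]
where the $T_A$ are bounded and the term $|Z|$ is absent for $r\le r_0$. The first term is at most $-cN$, because $\log(D/B)\le P+O(\kappa)\le-c$ there. Lemma \ref{l:form} gives $\mathcal K_\theta\preceq-cN$, and the claim follows for large $q'$.

For small $\kappa$, \eqref{energy} now gives
\[
\hn[\Gamma(G)]+\hn[\mathcal CG^2]\le C\log N\|f\|_q^q+C\|f\|_q^{q-1}S_N .
\]
If $\|f\|_q\le S_N$, we are done. Otherwise, by homogeneity, we may normalize $\|f\|_q=1$, and the left side is at most $C\log N$.

Slices with $r\ge a_0-\delta$ have $\hn$-mass of order $1/N$, and on the others $\mathcal C\ge cN$. Lemma \ref{l:lsi} therefore gives $\hn[G^2\log G^2]\le C\log N$. Outside $J'$ we have $\mathcal C\ge cN^\beta$, so $\hn[G^2\mathbf 1_{z\in J'}]\ge\frac12$. Apply Jensen's inequality under $G^2\hn$ conditioned on $\{z\in J'\}$:
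\[
\hn[f\mathbf 1_{z\in J'}]=\hn\big[G^2e^{-(\log G^2)/q'}\mathbf 1_{z\in J'}\big]\ge\tfrac12e^{-C\log N/q'} .
\]
Since $\X\le C\sqrt{\log N}$ in this normalization, the proposition follows.
\end{proof}

\section{The corrector}

Let $\hat L$ be the generator with rates $R(\eta,\eta')e^{P(z)\xi}$.

\begin{proposition}\label{p:corr}
There is $F$ satisfying Proposition \ref{p:test}(ii) such that, for $r\in[a,b]$,
\begin{equation}\label{correq}
P(r)\cM+e^{-F}\hat Le^F=c_N(r)+O_*(N^{-\beta/5}).
\end{equation}
The function $\Lambda=-\int_a^\cdot c_N/w$ satisfies Proposition \ref{p:test}(i), as well as $|\Lambda'|\le C\log N$ and $|\Lambda''|\le N^{C\beta}$. The jumps of $F$ are bounded. In every $L^p$, we have $\Gamma(F)=O((\log N)^C)$ and
\[
\sum_{\eta'}R(\eta,\eta')\,|\xi|\,|F(\eta')-F(\eta)|=O(N^{1/2+C\beta}).
\]
\end{proposition}

In the proof, $\equiv$ means equality up to $O_*(N^{-\beta/5})$ and up to a function of $r$. These functions of $r$ are collected in Section \ref{s:const}. We drop the index $r$, write $\chi$ for $\chi(\rho(u))$, and put $n=\lfloor N^\beta\rfloor$.

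\subsection{Quadratic functions}\label{s:quad}

Let $F_2=F_2[g]=N^{-1}\sum_{x<y}g(x,y)\be_x\be_y$, with $g$ symmetric and depending on $r$. Let $\mathsf d$ be the distance from $(x,y)$ to the nearer of $(0,0)$ and $(N+1,N+1)$. The kernel chosen in Section \ref{s:kernel} satisfies
\begin{equation}\label{gb}
|g|\le C\kappa\log(3N/\mathsf d),\qquad|\nabla g|\le C/\mathsf d+N^{C\beta-1},\qquad\sum|\nabla g|^2\le C\log N .
\end{equation}
The first bound also holds for $\partial_rg$, and for $\partial_r^2g$ with an extra factor $N^{C\beta}$. Put
\[
X_x=\frac1N\sum_{y\ne x}g(x,y)\be_y,\quad\bar X=\frac1N\sum_x\partial_r\rho(u_x)X_x,\quad Y_e=\frac1N\sum_{y\notin e}\big(g(x+1,y)-g(x,y)\big)\be_y .
\]
Then $\|X_x\|\le CN^{-1/2}$ and $N^2\sum_e\|Y_e\|^2\le C\log N$. A flip changes $r$ by $\pm1/N$, and so it also changes the centering and the kernel. Taking this into account,
\begin{align}
\nabla_eF_2&=(\eta_x-\eta_{x+1})\Big(Y_e+N^{-1}g(x,x+1)\big(\rho(u_{x+1})-\rho(u_x)\big)\Big),\label{inc1}\\
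\nabla_yF_2&=s_y\big(X_y-\bar X+N^{-1}F_2[\partial_rg]\big)+N^{-1}b_y(r)+O(N^{C\beta-3/2}),\label{inc2}
\end{align}
where the error is in $L^p$ and
\[
b_y=\frac1{2N^2}\sum_{x\ne x'}g(x,x')\partial_r\rho(u_x)\partial_r\rho(u_{x'})-\frac1N\sum_{x\ne y}g(y,x)\partial_r\rho(u_x).
\]
The jumps of $F_2$ are bounded, and their third powers contribute $O(N^{C\beta-1/2})$ to $e^{-F_2}\hat Le^{F_2}$. We now compute the contributions of the first two powers.

\medskip
\textbf{The bulk term.} Let $\mathsf J=\kappa^{-1}(-\rho'+2\chi p')$, evaluated at $x/N$. The rate of the bond $e$ in $\hat L$, multiplied by $\eta_x-\eta_{x+1}$, equals
\begin{align*}
\frac{N^2}\kappa(\be_x-\be_{x+1})+N\mathsf J&+\frac N\kappa p'\big(\chi'(\be_x+\be_{x+1})-2\be_x\be_{x+1}\big)\\
&+\frac N\kappa\big(P(z)-P(r)\big)\ell'(\eta_x-\eta_{x+1})^2+O(1).
\end{align*}
Multiply by the bracket in \eqref{inc1} and sum over $e$. By Lemma \ref{l:dual}(a), the second term of the bracket contributes only the constant $N^{-1}\sum\mathsf J\rho'g(x,x+1)$.

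Against $Y_e$, the first term gives exactly $\kappa^{-1}N^2\cS F_2$. The term $\be_x\be_{x+1}Y_e$ is negligible by Lemma \ref{l:dual}(b). The term $O(1)$ is negligible because $\sum\|Y_e\|\le C(\log N/N)^{1/2}$. In the second line we may replace $P(z)-P(r)$ by $P'Z_1$, and by \eqref{create} we may replace $(\eta_x-\eta_{x+1})^2$ by $2\chi$. We are left with
\begin{equation}\label{b1}
\frac{N^2}\kappa\cS F_2+N\sum_e\mathsf JY_e+\frac N\kappa\sum_e\big(p'\chi'(\be_x+\be_{x+1})+2P'Z_1\chi\ell'\big)Y_e .
\end{equation}
The second power gives $\frac{N^2}{2\kappa}\sum(\eta_x-\eta_{x+1})^2Y_e^2$. Applying Lemma \ref{l:dual}(b) to each bond, we may replace it by
\begin{equation}\label{b2}
\frac{N^2}\kappa\sum_e\chi Y_e^2 .
\end{equation}

\textbf{The boundary terms.} For $y\in I_\sigma$, put $\hat c_y=c_ye^{s_yp(\sigma)}$ and $j_y=s_y\hat c_y$. The Bernoulli means of $\sum_yj_y$ and $\sum_y\hat c_y$ are $h^\sigma_p$ and $h^\sigma_{pp}$. By \eqref{flip}, the flip rate in $\hat L$ is
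\[
N\hat c_y\big(1+s_yZ^\sigma+O(|Z|^2+1/N)\big),\qquad Z^\sigma=P'\ell(\sigma)Z_1+PZ_2 .
\]

Let $x_\sigma$ be the end site of $I_\sigma$, and let $X^\sigma$ be the part of $X_{x_\sigma}-\bar X$ that does not involve $I_\sigma$. By \eqref{gb}, $N(X_y-\bar X-X^\sigma)$ has norm $O(\log N)$. Up to an error of norm $N^{C\beta-1/4}$, it involves only the $\sqrt N$ sites nearest to $x_\sigma$. By Lemma \ref{l:dual}(b), its product with $j_y$ may be replaced by its mean.

In $NX^\sigma\sum_yj_y$, the monomials of $\sum j_y$ of degree at least two are negligible by Lemma \ref{l:dual}(b). Those of degree one may be moved to $x_\sigma$ by Lemma \ref{l:dual}(a). In all remaining terms, a window function multiplies a polynomial of bounded norm, so it may be replaced by its mean. The first two powers of \eqref{inc2} therefore contribute
\begin{equation}\label{b3}
wF_2[\partial_rg]+N\sum_\sigma\Big(h^\sigma_p+h^\sigma_{\varrho p}\be_{x_\sigma}+h^\sigma_{pp}Z^\sigma+\tfrac12h^\sigma_{pp}X^\sigma\Big)X^\sigma .
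\end{equation}
Here we used $w=h_p^0+h_p^1$, which follows from \eqref{ham}.

\medskip
\textbf{Cancellation of the linear terms.} The equation $w\partial_r\rho=\partial_p\cH$ says that $w\partial_r\rho=-\mathsf J'$, $\mathsf J(0)=h^0_p$ and $\mathsf J(1)=-h^1_p$. Also
\[
Y_e=X_{x+1}-X_x-N^{-1}g(x,x+1)(\be_x-\be_{x+1}).
\]
Summation by parts and Lemma \ref{l:dual} give $N\sum_e\mathsf JY_e+N\sum_\sigma h_p^\sigma X^\sigma\equiv0$.

\medskip
The remaining terms in \eqref{b1}--\eqref{b3} are quadratic. Their diagonal parts have the form $\sum k_y\be_y^2$ with $\sum|k_y|\le C\log N$, so they may be replaced by their means. To describe the off-diagonal parts, let $g$ now be a kernel on $[0,1]^2$. Put
\[
g_\sigma(v)=g(\sigma,v)-\int\partial_r\rho(u)g(u,v)\,du,
\]
and let $k^\sigma$ be the profile of $Z^\sigma$. Define $\mathcal Ag(u,v)=k(u,v)+k(v,u)$ and $\mathcal B(g)$ by
\begin{align*}
k(u,v)={}&\frac2\kappa(p'\chi')(u)\,\partial_1g(u,v)+\frac{2P'}\kappa(\ell(u)-1)\int\chi\ell'\,\partial_1g(\cdot,v)\\
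&+\sum_\sigma\big(h^\sigma_{\varrho p}\delta_\sigma(u)+h^\sigma_{pp}k^\sigma(u)\big)g_\sigma(v),\\
\mathcal B(g)(u,v)={}&\frac2\kappa\int\chi\,\partial_1g(\cdot,u)\,\partial_1g(\cdot,v)+\sum_\sigma h^\sigma_{pp}\,g_\sigma(u)g_\sigma(v).
\end{align*}
Consider the norm
\[
\|g\|_\bullet=\|g\|_{L^2}+\sum_\sigma\|g(\sigma,\cdot)\|_{L^2}+\|\partial_1g\|_{L^{3/2}_v(L^2_u)} .
\]
From this norm into $\mathbb B$, the map $\mathcal A$ is linear with bound $C$, and $\mathcal B$ is quadratic with bound $C/\kappa$.

Suppose that the lattice kernel, with difference quotients in place of $\partial_1$, is within $N^{C\beta-1/6}$ of $g$ in $\|\cdot\|_\bullet$. Suppose the same for its $r$-derivative in $L^2$. Then \eqref{riemann} gives
\begin{equation}\label{quad}
e^{-F_2}\hat Le^{F_2}\equiv\kappa^{-1}N^2\cS F_2+\cQ\big(w\partial_rg+\mathcal Ag+\mathcal B(g)\big).
\end{equation}

\subsection{The choice of the kernel}\label{s:kernel}

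Let $\phi_\sigma^{(k)}$ be the degree-$k$ part of $P\phi_\sigma$ in Lemma \ref{l:gen}(b).

\medskip
\textbf{The singular part.} We first solve $\cS G=-\phi_0^{(2)}$ on the half-line. Send $x<y$ to $(x,y-1)$, and extend to $\mathbb Z^2$ by reflection in the diagonal and in the two lines at height $\frac12$. Then $\cS$ becomes the lattice Laplacian, halved on the diagonals. So the equation becomes a Poisson equation on $\mathbb Z^2$, whose source has finite support and total mass $4h^0_{\varrho\varrho}$.

The potential kernel of the planar simple random walk is $\frac2\pi\log|x|+\mathrm{const}+O(|x|^{-2})$ \cite[Section 4.4]{LL}. Hence, for a suitable additive constant,
\begin{equation}\label{green}
G=\frac2\pi h^0_{\varrho\varrho}\log\frac N{\mathsf d}+G_0,\qquad|G_0|\le\frac{Cw}{\mathsf d},\qquad|\nabla G_0|\le\frac{Cw}{\mathsf d^2},
\end{equation}
with $G_0$ independent of $N$. Multiply $\kappa G$ by a smooth radial cutoff in $(u_x,u_{y-1})$, equal to one near the corner and supported within distance $\frac12$ of it. Add the analogous term for the right end, and call the result $g^s_N$.

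By \eqref{green}, $g_N^s$ is within $CN^{-1/6}$ in $\|\cdot\|_\bullet$ of the corresponding cut-off logarithm $g^s$ on $[0,1]^2$. Moreover $\|g^s\|_\bullet\le C\kappa$. If $\Delta g^s$ denotes the Laplacian away from the corners, which is smooth, then
\[
\kappa^{-1}N^2\cS F_2[g_N^s]\equiv-N\phi_0^{(2)}-N\phi_1^{(2)}+\cQ(\kappa^{-1}\Delta g^s).
\]

\textbf{The regular part.} Let $\Delta$ also denote the Neumann Laplacian on the square. We seek $g=g^s+g^\circ$ such that
\begin{equation}\label{riccati}
w\partial_rg+\kappa^{-1}\Delta g+\mathcal Ag+\mathcal B(g)+PW\quad\text{is constant on }[0,1]^2 .
\end{equation}
A constant kernel is harmless: $\cQ(1)\equiv0$, because $\sum\be_x=O(1/N)$.

Let $r_t$ be the flow of $w$ on $[a,b]$, started at $r$, and let $[\,\cdot\,]_0$ be the projection on mean zero. It suffices to solve
\[
g^\circ(r)=\int_0^\infty e^{t\Delta/\kappa}\big[w\partial_rg^s+\kappa^{-1}\Delta g^s+\mathcal Ag+\mathcal B(g)+PW\big]_0(r_t)\,dt .
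\]
On mean-zero kernels, the semigroup maps $H^{-3/5}$ to $H^{6/5}$ with norm at most $C(t/\kappa)^{-9/10}e^{-ct/\kappa}$. The first two derivatives of the flow grow at most like $e^{Ct}$. So the integral operator has norm $O(\kappa)$ from $C^2([a,b];\mathbb B)$ to $C^2([a,b];H^{6/5})$.

Since $\|\cdot\|_\bullet\le C\|\cdot\|_{H^1}$, the right side is a contraction on a ball of radius $C\kappa$. It preserves symmetry, and it preserves vanishing at $r=a$ and $r=b$. This gives $g^\circ$, with $\|g^\circ(r)\|_{H^{6/5}}\le C\kappa w(r)$.

Let $g_n^\circ$ be the projection of $g^\circ$ on the cosine modes of frequency at most $n$. It is within $Cn^{-1/5}$ of $g^\circ$ in $C^2([a,b];H^1)$. So \eqref{riccati} holds for $g^s+g_n^\circ$ up to $O(n^{-1/5})$ in $H^{-1}$.

Our lattice kernel is $g_N^s(x,y)+g_n^\circ(u_x,u_y)$, and it satisfies \eqref{gb}. On $g_n^\circ$, the operators $N^2\cS$ and $\Delta$ differ by $N^{C\beta}$ at neighboring pairs, and by $N^{C\beta-1}$ elsewhere. By \eqref{Qbound}, \eqref{riemann} and \eqref{quad},
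\begin{equation}\label{after2}
P\cM+e^{-F_2}\hat Le^{F_2}\equiv N\sum_\sigma\sum_{k\ne2}\phi_\sigma^{(k)} .
\end{equation}

\subsection{Treating the remaining boundary terms}\label{s:local}

We treat the left end; the right end is identical. The coefficients of $\phi_0^{(1)}$ add up to zero. So $\phi_0^{(1)}=-\cS v^{(1)}$ for a linear function $v^{(1)}$ of the window.

For $k\ge3$, put $\mathcal P=1+\cS/(4K)$. In degrees up to $K$, this is a Markov operator with spectrum in $[0,1]$. Define
\[
v^{(k)}=\frac1{4K}\sum_{i<n}\mathcal P^i\phi_0^{(k)},\qquad\text{so that}\qquad\phi_0^{(k)}+\cS v^{(k)}=\mathcal P^n\phi_0^{(k)} .
\]
Liggett's inequality \cite[Proposition VIII.1.7]{Li} says that, for stirring started from a fixed set, the probability that $k$ given sites are occupied is at most the product of the one-site probabilities. Hence the entries of $e^{t\cS}$ in degree $k\ge3$ are at most $C((1+t)^{-3/2}+N^{-3})$. Since $0\le\mathcal P\le e^{\cS/4K}$,
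\[
\|N\mathcal P^n\phi_0^{(k)}\|_-^2\le C\int_0^\infty e^{-t/N^2}\big((n+t)^{-3/2}+N^{-3}\big)dt\le Cn^{-1/2}.
\]
So this remainder is negligible. Let $v=\sum_{k\ne2}v^{(k)}$. The same bound shows that $\langle v,-\cS v\rangle$ converges as $n\to\infty$, and so does the product of $v$ with any fixed window function.

Add $\kappa v/N$ to $F_2$. The function $v$ involves at most $n+K$ sites, and its coefficients have $\ell^1$ norm $O(n)$. Up to $O(N^{C\beta-1/2})$, the new terms in $e^{-F}\hat Le^F$ are $N\cS v$ and
\begin{gather*}
N\Big(\sum_e\nabla_ev-\cS v\Big)+\sum_ep'(\eta_x-\eta_{x+1})\nabla_ev,\qquad\frac\kappa2\sum_e(\nabla_ev)^2+\kappa\sum_{y\in I_0}\hat c_y\nabla_yv,\\
N\sum_e(\eta_x-\eta_{x+1})Y_e\nabla_ev ,
\end{gather*}
where $r$ is held fixed in $\nabla_yv$. Each of these three expressions has norm at most $N^{C\beta}$. Up to an error of norm $N^{C\beta-1/4}$, each involves only the first $\sqrt N$ sites. So each may be replaced by its mean.

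The three means converge. Only $v^{(1)}$ contributes to the limit of the first. The second converges by the preceding paragraph. The third tends to zero, because $v$ has no component of degree two. Finally, $N\cS v$ cancels the terms with $\sigma=0$ on the right of \eqref{after2}.

Let $v'$ be the analogue of $v$ at the right end. Let $\zeta(r)$ be a smooth cutoff, equal to $1$ on $[a+2N^{-\beta},b-2N^{-\beta}]$ and supported in $[a+N^{-\beta},b-N^{-\beta}]$. Set
\[
F=\zeta(r)\big(F_2+\kappa(v+v')/N\big).
\]
Where $\zeta\ne1$, the quantities $P$ and $\|g\|_\bullet$ are $O(N^{-\beta})$, and $w\zeta'$ is bounded. So $(1-\zeta)P\cM$ is negligible. So are the errors $w\zeta'g$ and $(\zeta^2-\zeta)\mathcal B(g)$ that the cutoff introduces in \eqref{riccati}. This proves \eqref{correq}, with $c_N$ supported in the support of $\zeta$.

The bounds on $|F|$, on its jumps and on $\Gamma(F)$ follow from \eqref{gb}--\eqref{inc2} and $\langle v,-\cS v\rangle\le C$. The matrix of $F_2$ has zero diagonal and Hilbert--Schmidt norm $O(\kappa)$. By the Hanson--Wright inequality \cite{RV}, $\nu_r[e^{\pm4q'F}]\le C$ for small $\kappa$. Hence $\|e^{\pm F}\|_{4q'}\le N^\varepsilon$.

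\subsection{The constant terms}\label{s:const}

The function $c_N$ is the sum of the functions of $r$ dropped above. Each is at least linear in $P$, $g$, $v$ or $v'$, so it carries a factor $w$. Each has $r$-derivative $O(N^{C\beta})$. Consider the region where $\zeta=1$.

All but two of these functions converge boundedly after division by $w$. They are $Pc(r)$, the contribution of the constant kernel in \eqref{riccati}, the means in Section \ref{s:local}, and Riemann sums. The Riemann sums approximate $\int\chi g_\sigma^2$ and the integrals of $g$, of $\partial_1g$ and of the traces of $g$ against smooth functions.

The first exception is the mean of \eqref{b2}:
\[
\frac1\kappa\sum_e\sum_{y\notin e}\chi_x\chi_y\big(g(x+1,y)-g(x,y)\big)^2=\frac\kappa\pi\sum_\sigma(\chi h^\sigma_{\varrho\varrho})^2\log N+w\big(c_1(r)+o(1)\big).
\]
Indeed, the logarithm in \eqref{green} leads to $\sum x^2/(x^2+y^2)^2=\frac\pi4\log N+\mathrm{const}+o(1)$. The terms containing $\nabla G_0$ are absolutely summable. The terms containing $g_n^\circ$ converge, since $\nabla g_n^\circ\to\nabla g^\circ$ in $L^{5/2}$ and $\nabla g^s\in L^{5/3}$. The variation of $\chi$ and of the radial cutoff contributes a convergent integral.

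The second exception comes from the mean of $N\sum_yj_yX_y$, which is
\[
\sum_\sigma\ \sum_{x,y\in I_\sigma,\ x\ne y}g(x,y)\,\nu_r[j_y\be_x].
\]
Inside $I_\sigma$, the difference $g(x,y)-\frac{2\kappa}\pi h^\sigma_{\varrho\varrho}\log N$ converges, by \eqref{green} and the embedding $H^{6/5}\subset C^0$. Up to $O(1/N)$,
\[
\sum_{x,y\in I_\sigma}\nu_r[j_y\be_x]=\chi h^\sigma_{\varrho p},\qquad\sum_{y\in I_\sigma}\nu_r[j_y\be_y]=-\tfrac12\big(h^\sigma_{pp}-\chi'h^\sigma_p\big).
\]

Adding up, $c_N/w-\mathfrak c(r)\log N$ converges boundedly, where
\[
\mathfrak c=\frac\kappa{\pi w}\sum_\sigma h^\sigma_{\varrho\varrho}\big(\chi^2h^\sigma_{\varrho\varrho}+2\chi h^\sigma_{\varrho p}+h^\sigma_{pp}-\chi'h^\sigma_p\big).
\]
The same computation gives $|c_N|/w\le C\kappa\log N+O(1)$ on all of $[a,b]$. The set $\{\zeta\ne1\}$ has length $O(N^{-\beta})$ in $[a,b]$. Integrating in $r$ gives \eqref{gamma} and completes the proof of Proposition \ref{p:corr}. \qed

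\subsection{Proof of Proposition \ref{p:test}}

Only (iii) remains. If $r<a_0-\delta$, both $L\Phi$ and $\psi'(z)$ vanish. On the other slices, let $\mathcal G=\{|z-r|\le N^{2\beta-1/2}\}$. Its complement has probability at most $e^{-cN^{4\beta}}$, while $|L\Phi|\le e^{CN^{2\beta}}\omega(1+e^F)$ everywhere. By H\"older's inequality we may therefore compute on $\mathcal G$. When a function of $z$ serves as a multiplier in an $O_*$ estimate, we extend it by constants outside $\mathcal G$. Note that $\Gamma(z)\le C/N$.

We have $\sum_{\eta'}R(\eta,\eta')|\xi|^3\le CN$. Taylor expansion of $\varphi'=E\psi$ then gives
\begin{equation}\label{Lphi}
NL\varphi=E\psi'\cN+E\psi(\cM+\Lambda'\cN)+O(N^{\varepsilon-1/2}\omega).
\end{equation}
The multiplier $E\psi'/\omega$ is $O(N^\varepsilon)$, and its $z$-derivative is $O(N^{\varepsilon+1/2})$. So in the first term we may replace $\cN$ by $\Sigma(z)$, also after multiplication by $e^F$. It remains to show that the other terms are negligible.

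Suppose that $r\notin[a+N^{-\beta}/2,b-N^{-\beta}/2]$. Then $L\Phi=L\varphi$. The multiplier $M=E\psi/\omega$ satisfies $|M|+\Gamma(M)^{1/2}\le N^{\varepsilon-\beta}$. This is because it contains the factor $d(z)$ and, to the right of $J$, the factor $\exp(-N\int_a^z\vartheta)$. Since $\cM=O_*(1)$ and $|\Lambda'|\le C\log N$, the second term of \eqref{Lphi} contributes at most $N^{\varepsilon-\beta}\X$.

On the remaining slices, $\Phi=\varphi e^F$ on $\mathcal G$ and at neighboring configurations. An integration by parts in the definition of $\varphi$ gives $\varphi'/\varphi=NP(z)+O(N^{C\beta})$. Hence
\[
\varphi(z+\xi/N)=\varphi(z)e^{P(z)\xi}\big(1+O(|\xi|N^{C\beta-1})\big).
\]
Moreover, $M'=\varphi'/(N\varphi)-P(r)$ satisfies $|M'|+\Gamma(M')^{1/2}\le N^{C\beta-1/2}$. By \eqref{Lphi}, Lemma \ref{l:gen}(b) and the last bound of Proposition \ref{p:corr},
\[
NL\Phi-e^FE\psi'\cN=N\varphi e^F\Big(P(r)\cM+e^{-F}\hat Le^F+w(r)\Lambda'(r)+O_*(N^{C\beta-1/2})\Big).
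\]
Since $w\Lambda'=-c_N$, the bracket is $O_*(N^{-\beta/5})$ by \eqref{correq}. The multiplier $M=N\varphi e^F/\omega$ satisfies $\||M|+\Gamma(M)^{1/2}\|_{2q'}\le N^\varepsilon$. As $\varepsilon\ll\beta$, this proves (iii). \qed

\appendix
\section{Appendix}

\subsection{The transition path}\label{a:path}

We construct a slow manifold by the Lyapunov--Perron method; compare \cite[Chapters 6 and 9]{He}. Write $\rho=r+\kappa y$, $\ell=1+\kappa l$ and $p=P\ell$, where $y\in H^1$ and $l\in H^{4/3}$ have mean zero. The function
\[
\frac{\cH}P=\kappa\int\big(-y'l'+P\chi(\rho)l'^2\big)+\sum_\sigma\frac{h^\sigma(\rho(\sigma),P\ell(\sigma))}P
\]
is smooth, including at $P=0$. At $\kappa=0$ it equals $P^{-1}(1-e^{-P})(Be^P-D)$. So, for bounded $(y,l)$ and small $\kappa$, the equation $\cH/P=0$ determines $P=\log(D/B)+O(\kappa)$ as a smooth function of $(r,y,l)$.

Put $w=\sum_\sigma h^\sigma_p$, and let $\Delta$ be the Neumann Laplacian on $[0,1]$. Hamilton's equations become $\dot r=w$, $\dot P=\mathsf bP$, and
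\begin{align*}
\kappa\dot y&=\Delta y+\mathcal F_1,&\mathcal F_1&=2P\,\partial^*(\chi l')+\sum_\sigma h^\sigma_p\delta_\sigma-w,\\
-\kappa\dot l&=\Delta l+\mathcal F_2,&\mathcal F_2&=\kappa P\chi'l'^2+\sum_\sigma P^{-1}h^\sigma_\varrho\delta_\sigma+\mathsf b\ell .
\end{align*}
Here $\partial^*$ is the adjoint of $\partial_u$, and $\mathsf b$ is the number that makes $\mathcal F_2$ have mean zero. The maps $\mathcal F_1$ and $\mathcal F_2$ are smooth, with values in $H^{-2/3}$ and $H^{-3/5}$ respectively. Their derivatives in $(y,l)$, and those of $w$, are $O(\kappa)$. The only exception is one term of $\mathcal F_1$, which is linear in $l$.

Cut off $w$ outside a neighborhood of $\mathcal I$. Given a map $r\mapsto(y,l)$, let $r_t$ be the resulting flow. Define a new map by
\[
y(r)=\frac1\kappa\int_0^\infty e^{t\Delta/\kappa}\mathcal F_1(r_{-t})\,dt,\qquad l(r)=\frac1\kappa\int_0^\infty e^{t\Delta/\kappa}\mathcal F_2(r_t)\,dt .
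\]
Each integral has to gain fewer than two derivatives, so it converges at $t=0$. Derivatives of the flow grow at most like $e^{Ct}$, while the semigroup decays like $e^{-\pi^2t/\kappa}$.

Fix $k$. For small $\kappa$, the map preserves a product of two balls in $C^k$, of radii independent of $\kappa$, where the radius for $l$ is chosen first. It is a contraction in $C^0$ once the norm of $l$ is given a large fixed weight. So it has a fixed point in $C^{k-1}$, which solves the equations for $y$ and $l$ on $\mathcal I$.

Read these equations as second-order equations in $u$, first for $l$ and then for $y$. This converts regularity in $r$ into regularity in $u$. For large $k$ we obtain the $C^6$ bounds.

The Hamiltonian vector field is tangent to $\{\cH=0\}$. So the remaining equation $wP'=\mathsf bP$ holds where $P\ne0$, and hence everywhere by continuity. It shows that $w$ vanishes at the two simple zeros of $P$. Since $w=D-B+O(\kappa)$ in $C^1$, it has no other zeros. Finally, divide $\ell$ and multiply $P$ by $\int\ell\,\partial_r\rho=1+O(\kappa^2)$. This proves Proposition \ref{p:path}. \qed

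\subsection{The action of the generator}\label{a:gen}

For an exchange, $\xi=(\eta_x-\eta_{x+1})(\ell(u_{x+1})-\ell(u_x))$. The logarithm of $\hn(\eta^e)/\hn(\eta)$ is the same expression with $\mu$ in place of $\ell$. For a flip at $y\in I_\sigma$, the normalization $\int\ell\,\partial_r\rho=1$ gives
\begin{equation}\label{flip}
\xi=s_y(\ell(\sigma)+Z_2)+O(1/N),\qquad\log\frac{\hn(\eta^y)}{\hn(\eta)}=s_y(\mu(\sigma)+Z_3)+O(1/N),
\end{equation}
where $Z_2$ and $Z_3$ are the statistics with profiles $\partial_r\ell$ and $\partial_r\mu$. To the left of $\mathcal I$, we have $\xi=s_y+O(\kappa)$, and the ratio of the measures is bounded.

Let $\cH_0$ be the integral term of $\cH$. For smooth $k$ with derivatives $O(\kappa)$, Taylor expansion and summation by parts give
\begin{equation}\label{bulk}
\begin{split}
&\frac{N^2}\kappa\sum_e\Big(e^{(\eta_x-\eta_{x+1})(k(u_{x+1})-k(u_x))}-1\Big)=N\cH_0(\rho_r,k)+O(1)\\
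&\quad+\frac1\kappa\Big(\sum_x(k''+\chi'k'^2)\be_x+Nk'(0)\be_1-Nk'(1)\be_N-\sum_xk'^2\be_x\be_{x+1}\Big).
\end{split}
\end{equation}
The exchange parts of $\mathcal K_\theta$ and $\mathcal K_\theta^*$ are \eqref{bulk} with $k=\theta\ell$ and $k=\mu-\theta\ell$ respectively. Their flip parts are given by \eqref{flip}.

\begin{proof}[Proof of Lemma \ref{l:gen}]
(a) Substitute $\theta=P(r+Z_1)+T$. Expand to first order in the statistics, and expand the window functions in the monomials $\be_A$. This gives the stated form, provided that we identify the constant term and show that the linear terms cancel at $T=0$.

Both can be read off from a macroscopic functional. Replace $\eta$ by a profile $\rho$, and each window function by its Bernoulli mean at density $\rho(\sigma)$. Let $z(\rho)$ be the reaction coordinate of $\rho$, so that $Dz=\ell_r+Z_2$. With $r=\int\rho$, let
\[
\mathcal J(\rho)=\int\Big(\rho\log\frac\rho{\rho_r}+(1-\rho)\log\frac{1-\rho}{1-\rho_r}\Big),\qquad D\mathcal J=\log\frac\rho{1-\rho}-\mu-Z_3 .
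\]
Then $\mathcal K_\theta/N$ becomes $\cH(\rho,\theta Dz)$, and $\mathcal K_\theta^*/N$ becomes $\cH(\rho,\theta Dz+D\mathcal J)$. For the latter, use $\cH_0(\rho,k)=\cH_0(\rho,\log\frac\rho{1-\rho}-k)$ and the change of variables $\eta\mapsto\eta^y$. Since $D\mathcal J(\rho_r)=0$, the constant term is as stated.

At $T=0$ both functionals have the form $\cH(\rho,D\mathcal U(\rho))$, with $\mathcal U=V(z)$ or $\mathcal U=V(z)+\mathcal J$. In both cases $D\mathcal U(\rho_r)=p_r$ for all $r$, so $D^2\mathcal U\,\partial_r\rho_r=\partial_rp_r$. By \eqref{ham}, the first variation at $\rho_r$ is
\[
\partial_\rho\cH+D^2\mathcal U\,\partial_p\cH=-w\partial_rp_r+w\partial_rp_r=0 .
\]
Test this against perturbations of mean zero. It shows that the window functions $\phi_\sigma$ are flat, and that the linear statistics add up to a multiple of $\sum\be_x=O(1/N)$.

(b) Up to a bounded term, $\cM=\mathcal K_\theta/\theta$ at $\theta=P(z)$. The quotient is smooth in $\theta$. So its constant and linear terms vanish also at the zeros of $P$, by continuity.

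The $O(1)$ terms above are, up to $O(|Z|+1/N)$, window functions with coefficients smooth in $r$. Expanding to second order, we therefore find that $\cM$ is the sum of $N(\phi_0+\phi_1)$, of an error $O(N|Z|^3+|Z|+1/N)$, and of finitely many terms
\[
\Pi,\qquad Z\Pi,\qquad NZ\be_A\ \ (A\ne\emptyset),\qquad NZZ'\be_A,\qquad\be_A ,
\]
with $A$ contained in one window.

By Lemma \ref{l:dual}, the terms $\Pi$ and $N(\be_y-\be_{y+1})$ are $O_*(1)$, and so is $N\be_A$ for $|A|\ge2$. Also $\be_A=O_*(N^{-1/2})$ for $A\ne\emptyset$. So, up to $O_*(N^{-1/2})$, only $\Pi$, $NZ\be_1$, $NZ\be_N$, $NZZ'$ and constants remain from this list. By \eqref{riemann}, they add up to $\cQ(W)+c(r)$.

The Bernoulli mean of $P\phi_\sigma$ has second derivative $h^\sigma_{\varrho\varrho}$, which identifies the sum of its degree-two coefficients. Finally, $\cN=N^{-1}\partial_\theta(\mathcal K_\theta/\theta)$ is a sum of window functions up to $O(|Z|+1/N)$. By \eqref{ham}, its mean is
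\[
\partial_\theta\frac{\cH(\rho_r,\theta\ell_r)}\theta\Big|_{\theta=P}=\frac wP . \qedhere
\]
\end{proof}

\subsection{The logarithmic Sobolev inequality}\label{a:lsi}

Let $\nabla_{xy}$ denote the increment under the exchange of sites $x$ and $y$. We use the following theorem of Lee and Yau \cite{LY}. If $\mathsf u$ is the uniform measure on configurations of $k$ particles on $n$ sites, and $k/n$ lies in a compact subset of $(0,1)$, then
\[
\mathsf u\big[G^2\log(G^2/\mathsf u[G^2])\big]\le\frac Cn\sum_{x,y}\mathsf u[(\nabla_{xy}G)^2].
\]

\begin{proof}[Proof of Lemma \ref{l:lsi}]
Fix a small $t>0$. For small $\kappa$, write $\rho_r(u_x)=(1-t)r+t\pi_x$ with $\pi_x\in[0,1]$. Sample $\nu_r$ as follows. Each site is \emph{free} with probability $1-t$, and then has density $r$. Otherwise it is \emph{frozen}, and has density $\pi_x$. Let $\mathsf o$ record the frozen sites and their values.

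Put $\mathsf m=G^2\bn$, and draw $\mathsf o$ given $\eta$ by the same conditional law as under $\nu_r$. Let $H$ be the relative entropy of $\mathsf m$ with respect to $\nu_r$, and let $H_{\mathsf o}$ be that of the two laws of $\mathsf o$. It suffices to bound $H$.

The variable $\mathsf o$ can be generated from the values of $\eta$ on an independent random set of density $Ct$. So data processing and Shearer's inequality for product measures give $H_{\mathsf o}\le CtH$.

Given $\mathsf o$, the measure $\nu_r$ is homogeneous on the free sites, and $\mathsf m$ has density proportional to $G^2$ with respect to a uniform measure $\mathsf u$. Under $\mathsf m$, at most $C'tN$ sites are frozen, except with exponentially small probability. The exceptional event contributes $O(1)$ to $H$. Outside it, the Lee--Yau inequality applies to $\mathsf u$.

Let $\Xi=\sum_{x\text{ frozen}}(\eta_x-r)$. The binomial probability of the required number of free particles is at least $N^{-C}e^{-C\Xi^2/N}$. Under $\nu_r$, the variable $\Xi$ is a sum of independent bounded terms with total mean $O(1)$. The entropy inequality gives $\mathsf m[\Xi^2/N]\le C(H_{\mathsf o}+1)$, with $C$ independent of $t$. By the chain rule for entropy,
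\[
H\le CtH+\frac CN\sum_{x,y}\bn[(\nabla_{xy}G)^2]+C\log N .
\]

Write the exchange of $x$ and $y$ as a product of fewer than $2N$ neighboring exchanges, using each bond at most twice. The intermediate configurations have comparable weights, because $\mu$ has bounded variation. Hence
\[
\bn[(\nabla_{xy}G)^2]\le CN\sum_e\bn[(\nabla_eG)^2].
\]
Choosing $t$ small completes the proof.
\end{proof}

\end{document}
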